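# Global Well-posedness of Compressible Viscous Surface Waves with Physical Vacuum and Large Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a horizontally periodic layer of viscous polytropic gas under gravity, with a rigid bottom and a free surface without surface tension. The atmospheric pressure may vanish, in which case the surface is a physical vacuum boundary. In two and three dimensions and for every adiabatic exponent $\gamma>1$, we prove global well-posedness for data of arbitrary size whose horizontal variation is small. No symmetry is imposed, the density need only be measurable in the vertical direction, and the estimates are uniform in the atmospheric pressure. The solution converges to hydrostatic equilibrium and its energy decays like $t^{-(2-1/\gamma)}$, which is optimal in the vacuum case. The main tool is a new good unknown, for which the tangential energy grows at a polynomial rate independent of the number of derivatives.

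## 1. Introduction

### 1.1. Formulation of the problem

We study a viscous gas occupying the layer
$$\Omega(t)=\{(y_h,y_d)\in\mathbb T\times\mathbb R:\ \eta(t,y_h)<y_d<0\},\qquad \mathbb T=(\mathbb R/\mathbb Z)^{d-1},\quad d=2,3.$$
The $y_d$-axis points **downwards**, so the free surface $\Sigma(t)=\{y_d=\eta\}$ lies above the bottom $\{y_d=0\}$. With $D$ the horizontal gradient and $\mathcal N=(-D\eta,1)$, the equations are
$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0&\text{in }\Omega(t),\\ \rho(\partial_tu+u\cdot\nabla u)+\nabla P=\operatorname{div}\mathbb Su+\rho e_d&\text{in }\Omega(t),\\ \partial_t\eta=u\cdot\mathcal N,\quad (PI-\mathbb Su)\mathcal N=p\mathcal N&\text{on }\Sigma(t),\\ u=0&\text{on }\{y_d=0\}.\end{cases}\tag{1.1}$$
Here $P=\rho^\gamma$ with $\gamma>1$, and $p\ge0$ is the atmospheric pressure. The period, gravity and the constant in the pressure law are normalized by the choice of units. The viscous stress is
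$$\mathbb Su=\mu\big(\nabla u+\nabla u^T-\tfrac2d\operatorname{div}u\,I\big)+\mu'\operatorname{div}u\,I,$$
with constants $\mu>0$ and $\mu'\ge0$, where $\mu'>0$ if $d=2$. Set
$$\alpha=\frac1{\gamma-1},\qquad \kappa=\frac1{\alpha+1}=1-\frac1\gamma,\qquad h(\rho)=(\alpha+1)\rho^{\gamma-1},\qquad \Psi(s)=(\kappa s_+)^{\alpha+1},$$
so that $h$ is the enthalpy and $P=\Psi(h(\rho))$. Let $h_p=h(p^{1/\gamma})$. The equilibrium of total mass $\mathcal M$ is
$$\bar\rho=\Psi'(y_d+a_*),\qquad \bar P=\Psi(y_d+a_*),\qquad \bar\eta=h_p-a_*,\qquad\text{where }\Psi(a_*)=p+\mathcal M .$$
If $p=0$, then $\bar\rho^{\gamma-1}$ vanishes linearly at the surface. This is the physical vacuum. We measure the distance to the equilibrium of the same mass by
$$E=\frac12\int_{\Omega(t)}\rho|u|^2+U-\bar U,\qquad U=\int_{\Omega(t)}\Big(\frac{\rho^\gamma}{\gamma-1}+p-\rho y_d\Big),$$
where $\bar U$ is the equilibrium value of $U$.

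### 1.2. Related results

The study of incompressible viscous surface waves goes back to Beale [1]. Without surface tension, Guo and Tice [9] obtained global decaying solutions by a two-tier energy method. For compressible fluids with $p>0$, small perturbations of equilibrium were treated by Jang, Tice and Wang [11] in the periodic layer and by Gui and Zhang [8] in the infinite layer. Sun and Wang [18] removed the low frequency assumption in the infinite layer and included $d=2$. These works require smooth densities bounded away from zero.

With vacuum, most global results concern one-dimensional or symmetric flows; see Okada [16], Zlotnik and Ducomet [21], Ou [17], and Luo, Xin and Zeng [15]. Gui, Wang and Wang [7] proved local well-posedness in a three-dimensional layer for $\gamma=2$, without gravity. Global perturbative results without symmetry are available for other models, including damped Euler flow [19], a hydrostatic model [13], and expanding gases with degenerate viscosity [20].

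The closest result is that of Cheng, Lin and Wang [2]. They prove stability of slowly rotating viscous stars under small axisymmetric perturbations for $4/3<\gamma<2$, with the same sharp decay rate as below. In the absence of boundaries and vacuum, large solutions near one-dimensional flows were constructed by Lu and Zhang [14]. Tangential regularity for discontinuous densities is used, for instance, in [4].

We are not aware of an earlier global result for genuinely multi-dimensional solutions of (1.1) with $p=0$, or with data far from equilibrium. We treat both at once.

## 2. Main results

### 2.1. Reformulation in Lagrangian coordinates

Let $\Omega=\mathbb T\times(0,1)$, with points $x=(x_h,z)$, top $\Sigma=\{z=0\}$ and bottom $\Sigma_b=\{z=1\}$. Let $X(t):\Omega\to\Omega(t)$ be the particle map. Thus $\xi=X-(x_h,0)$ is periodic and $X_d=0$ on $\Sigma_b$. Put
$$v=\partial_tX,\qquad F=\nabla X,\qquad J=\det F,\qquad A=JF^{-T},\qquad \nabla_X\phi=\nabla\phi\,F^{-1},$$
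and define $\operatorname{div}_X$ and $\mathbb S_X$ accordingly. We choose labels for which the conserved density $\varrho=\rho J$ depends only on $z$ (see Remark 2.3). On $\mathbb V=\{\phi\in H^1(\Omega;\mathbb R^d):\phi|_{\Sigma_b}=0\}$, problem (1.1) reads
$$\int_\Omega\varrho\,v_t\cdot\phi+L[v,\phi]=\mathcal P[\phi]\quad(\phi\in\mathbb V),\qquad (X,v)|_{t=0}=(X_0,v_0),\tag{2.1}$$
where
$$L[v,\phi]=\int_\Omega J\,\mathbb S_Xv:\nabla_X\phi,\qquad \mathcal P[\phi]=\int_\Omega(P-p)A:\nabla\phi+\varrho\phi_d,\qquad P=(\varrho/J)^\gamma .$$

### 2.2. Statement of the results

Let $\|\cdot\|$ be the norm of $L^2(\Omega)$, and set
$$|f|_s^2=\sum_{i<d}\|\partial_i^sf\|^2,\qquad \|f\|_{\mathcal W}=\sum_{s\le2}\|D^sf\|_\infty,\qquad r=z+p^\kappa,\qquad \mathsf m=r^{\alpha+1}.$$
Given $N\ge10$, a *strong solution* on $[0,T]$ is a solution of (2.1) with $\inf J>0$ and
$$v\in C([0,T];\mathbb V),\qquad |\sqrt\varrho\,v|_N\in L^\infty(0,T),\qquad \|\sqrt\varrho\,v_t\|+|\nabla v|_N+\|\nabla v\|_{\mathcal W}\in L^2(0,T).$$

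**Theorem 2.1.** *Let $d=2$ or $3$, $\gamma>1$ and $M\ge1$. There are $N\ge10$ and $\varepsilon_0,C>0$, depending only on $M,\gamma,\mu,\mu'$, with the following property. Let $0\le p\le M$ and $v_0\in\mathbb V$, and assume*
$$M^{-1}r^\alpha\le\varrho\le Mr^\alpha,\qquad |F_0|\le M,\qquad J_0\ge M^{-1},\qquad \|\nabla v_0\|\le M,\tag{2.2}$$
$$\varepsilon:=\|DF_0\|_\infty+\|D^2F_0\|_\infty+|F_0|_N+|\sqrt\varrho\,v_0|_N\le\varepsilon_0.\tag{2.3}$$
*Then (2.1) has a unique global strong solution. Each $X(t)$ is a bi-Lipschitz map onto a layer $\Omega(t)$ as in Section 1.1, and almost everywhere*
$$|F|+J^{-1}+\int_0^\infty|\nabla v(s,x)|\,ds\le C,\qquad C^{-1}\le\frac{\rho^{\gamma-1}}{p^\kappa+y_d-\eta}\le C.\tag{2.4}$$
*For all $t\ge0$,*
$$E+\|v\|_{H^1}^2+\|P-\bar P\|^2_{L^2(\Omega(t))}+\|\eta-\bar\eta\|_{L^{\alpha+2}}^{\alpha+2}\le C(1+t)^{-(2-1/\gamma)},\tag{2.5}$$
$$|F|_9\le C\varepsilon^{10/(N+1)},\qquad |F|_N\le C\varepsilon(1+t)^C.\tag{2.6}$$

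**Theorem 2.2.** (1) *For $p=0$, $\varrho=z^\alpha$, $X_0=(x_h,z-1)$ and $v_0=0$, one has*
$$E(t)\ge c(1+t)^{-(2-1/\gamma)}\qquad\text{and}\qquad\int_0^\infty\|\operatorname{div}u\|_\infty\,dt=\infty .$$

(2) *Let $(\varrho_n,X_0,v_0)$ satisfy (2.2)–(2.3) with $p=p_n\to0$, and let $\varrho_n\to\varrho$ a.e. Then the corresponding solutions $X^n$ converge to the vacuum solution $X$ with data $(\varrho,X_0,v_0)$, in the sense that $\sup_{t\ge0}\|X^n(t)-X(t)\|_{H^1}\to0$.*

**Remark 2.3.** Labels with $\varrho=\varrho(z)$ are obtained by taking $X_0=(\varphi(x_h),\psi(x_h,z))$. Here $\varphi$ carries Lebesgue measure to the normalized column mass, and $\psi$ is the level above which the fraction $\int_0^z\varrho/\int_0^1\varrho$ of the column's mass lies. Condition (2.3) then asks for regularity only along these level surfaces.

Every planar datum satisfying (2.2) has $\varepsilon=0$. The theorem therefore allows large shear, large density jumps, heavy layers above light ones, and arbitrarily large energy. No compatibility condition on the stress is needed.

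**Remark 2.4.** Both $N$ and $\varepsilon_0$ depend on $M$. The proof uses periodicity, so the theorem does not include the infinite layer of [18]. For $p=0$, it does not include densities that jump to vacuum.

### 2.3. Strategy of the proof

Let $m$ be $p$ plus the weight of the gas above a particle. The pressure relaxes to $m$ on the time scale $1/m$. When $p=0$, a layer of thickness $t^{-\kappa}$ thus stays far from equilibrium, and $\|\nabla u\|_\infty$ is in general of order $1/t$, with a large constant. This mechanism, and the comparison of the pressure with the integrated weight, also appear in [2].

We make an a priori smallness assumption only on a quantity $\mathfrak h$ that vanishes for planar flows. In Section 4 it yields pointwise bounds and energy decay, through the integrated momentum of Kazhikhov and Shelukhin [12] and Hoff's estimate [10]. As in [9], we recover the assumption by combining low-order decay with high-order growth. Since the decay has little room to spare, the growth exponent of $|F|_N$ must be independent of $N$.

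This is the main difficulty. Equilibria are invariant under relabeling, so $DF$ does not decay, and direct commutation loses a power of $t$ with each derivative. The enthalpy perturbation used in [18] removes this loss for $p>0$, but near vacuum its commutators involve singular vertical forces. In Sections 5 and 6 we replace it by a good unknown that contains a correction integrated along the vertical fibres. All remaining errors are then either absorbed by the dissipation or of relative size $1/t$. Section 7 closes the argument.

### 2.4. Notation

The constants $c,C$ and those in $\lesssim$ and $\sim$ depend only on $M,\gamma,\mu,\mu'$. Constants that also depend on $N$ are written $C_N$. We put $\langle t\rangle=1+t$, and $f^{\rm av}$ is the horizontal mean of $f$. The columns of $A$ are $A_1,\dots,A_d$, and a repeated index $j$ runs from $1$ to $d-1$. The norms of $\mathbb V'$ and $L^2(0,1;H^{-1}(\mathbb T))$ are $\|\cdot\|_*$ and $\|\cdot\|_-$. Functions on $\mathbb T$ are regarded as functions on $\Omega$. Integrals without a domain are over $\Omega$.

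## 3. Preliminaries

### 3.1. Hydrostatic variables

For a strong solution with $\inf\partial_zX_d>0$, define
$$m=p+\int_0^z\rho\,\partial_zX_d\,dz',\qquad\sigma=m^{1/\gamma},\qquad\pi=P-m,\qquad\theta=\log\frac Pm,\qquad\vartheta=\frac\rho\sigma-1 .$$
Let $H=h(\sigma)-X_d-a(t)$, where $a(t)$ is chosen so that $H_b=H|_{\Sigma_b}$ has mean zero. Since $dh(\sigma)=dm/\sigma$,
$$\partial_zH=\vartheta\,\partial_zX_d,\qquad G:=Dm-\rho DX_d=\rho DH-\vartheta Dm.\tag{3.1}$$
For $\phi\in\mathbb V$ we always write $w=A^T\phi$. Then
$$\operatorname{div}w=J\operatorname{div}_X\phi,\qquad w\cdot\nabla m=\varrho\phi_d+G\cdot w_h.\tag{3.2}$$
Since $m=p$ on $\Sigma$, integration by parts gives
$$\mathcal P[\phi]=\int\pi\operatorname{div}w-G\cdot w_h=\int\pi\operatorname{div}w+\vartheta Dm\cdot w_h+H\,D\cdot(\rho w_h).\tag{3.3}$$
Hence $\mathcal T=(\mathbb S_Xv-\pi I)A$ and its last column $\tau$ satisfy
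$$\partial_z\tau=\varrho v_t-\partial_j\mathcal T_j+G_jA_j,\qquad\tau|_\Sigma=0.\tag{3.4}$$

The column $A_d$ depends only on $DX$, its horizontal components are linear in $DX_d$, and $J=A_d\cdot\partial_zX$. It follows that
$$\partial_z\phi_d-\partial_zX_d\operatorname{div}_X\phi=\Gamma_1(F)[D\phi]+\Gamma_2(F)[DX_d,\partial_z\phi],\tag{3.5}$$
with $\Gamma_1$ linear, $\Gamma_2$ bilinear, and both smooth in $F$. We also have
$$m_t=\int_0^z\rho\,(\partial_zv_d-\partial_zX_d\operatorname{div}_Xv)\,dz'.\tag{3.6}$$

### 3.2. The normal stress

Let $\nu=2\mu(1-1/d)+\mu'>0$, and let $n=A_d/|A_d|$ be the normal to the material surfaces $\{z=\text{const}\}$. Up to terms linear in $Dv$, we have $\mathbb Su\,n=(\mu I+(\nu-\mu)n\otimes n)\partial_nu$. This matrix is invertible, so
$$\nabla_Xv=\Gamma_3(DX)[\mathbb S_Xv\,A_d,\,Dv],\qquad \mathbb S_Xv\,A_d=\pi A_d+\tau,\tag{3.7}$$
where $\Gamma_3$ is linear and depends smoothly on $DX$.

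The surface divergence of $u$ is $\partial_t\log|A_d|$, so $\mathbb Su\,n\cdot n=\nu\operatorname{div}u-2\mu\,\partial_t\log|A_d|$. Since $\theta_t=-\gamma\operatorname{div}u-m_t/m$, we obtain
$$\theta_t+\frac\gamma\nu m(e^\theta-1)=f:=-\frac{m_t}m-\frac\gamma\nu\Big(2\mu\,\partial_t\log|A_d|+\frac{\tau\cdot A_d}{|A_d|^2}\Big).\tag{3.8}$$

### 3.3. Local well-posedness

The following is a variant of the result of [7] that needs no vertical regularity.

**Proposition 3.1.** *Let $N\ge10$. Suppose that $0<\varrho\le R$, $J_0\ge1/R$,*
$$\|F_0\|_{\mathcal W}+|F_0|_N+\|\nabla v_0\|+|\sqrt\varrho\,v_0|_N\le R,$$
*and $L[\phi,\phi]\ge R^{-1}\|\nabla\phi\|^2$ on $\mathbb V$ at $t=0$. Then (2.1) has a strong solution on an interval whose length depends only on $R$ and $N$. Strong solutions are unique.*

*Proof.* In this proof, constants depend on $R$ and $N$. Let $\mathcal K$ be the closed set of $\tilde v\in L^2(0,T;\mathbb V)$ with $\int_0^T(|\nabla\tilde v|_N^2+\|\nabla\tilde v\|_{\mathcal W}^2)\le K^2$. If $T\le1$ and $K\sqrt T$ is small, then $X=X_0+\int_0^t\tilde v$ obeys the assumed bounds with $2R$.

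Solve the linear problem (2.1) with this $X$ by Galerkin's method. The time derivatives of $L$ and $\mathcal P$ are bounded by $C\|\nabla\tilde v\|_\infty$, so testing with $v_t$ gives
$$\sup_t\|\nabla v\|^2+\int_0^T\|\sqrt\varrho\,v_t\|^2\le C .$$
Applying $\partial_i^N$ and using (A.3)–(A.4) gives
$$\frac d{dt}|\sqrt\varrho\,v|_N^2+c|\nabla v|_N^2\le C\big(1+|\nabla v|_{N-1}^2+\|\nabla v\|_{\mathcal W}^2\big).$$

The stress $\mathsf T=(\mathbb S_Xv-(P-p)I)A$ satisfies $\partial_z\mathsf T_d=\varrho v_t-\varrho e_d-\partial_j\mathsf T_j$ and $\mathsf T_d|_\Sigma=0$. By (A.5),
$$\|\mathsf T_d\|_{\mathcal W}^2\le C(1+\|\nabla v\|_\infty+|\nabla v|_8)(1+\|\sqrt\varrho\,v_t\|+\|\nabla v\|+|\nabla v|_1).$$
The first identity in (3.7) and Young's inequality now give
$$\|\nabla v\|_{\mathcal W}\le C(1+\|\sqrt\varrho\,v_t\|+\|\nabla v\|+|\nabla v|_8).$$
Interpolating the norms of order below $N$, we find $v\in\mathcal K$ for some $K=K(R,N)$. To justify these estimates, first mollify $X$ and $v_0$ in $x_h$; difference quotients then show that all the norms are finite.

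Solutions associated with two maps $X^1,X^2$ satisfy
$$\frac d{dt}\|\sqrt\varrho(v^1-v^2)\|^2+c\|\nabla(v^1-v^2)\|^2\le C(1+\|\nabla v^2\|_\infty^2)\|F^1-F^2\|^2.\tag{3.9}$$
Hence $\tilde v\mapsto v$ is a contraction in $L^2(0,T;\mathbb V)$ for small $T$. Uniqueness follows from (3.9) and Gronwall's inequality. ∎

As usual, the identity obtained by testing with $v_t$ is justified by testing the sum of the equations at times $t$ and $t+s$ with $(v(t+s)-v(t))/s$. Together with the Galerkin estimate, it gives continuity in $\mathbb V$.

### 3.4. The relative energy

For $a\in\mathbb R$ define the nonnegative functions
$$R_a=\frac{\rho^\gamma}{\gamma-1}-\rho(y_d+a)+\Psi(y_d+a),\qquad S(s)=\int_{h_p}^s(\Psi-p).$$
Direct integration gives $U=a\mathcal M-S(a)+\int_{\Omega(t)}R_a+\int_{\mathbb T}S(\eta+a)$. The function $a\mathcal M-S(a)$ attains its maximum $\bar U$ at $a_*$. Therefore, for every $a$,
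$$0\le U-\bar U=\int_{\Omega(t)}R_{a_*}+\int_{\mathbb T}S(\eta+a_*)\le\int_{\Omega(t)}R_a+\int_{\mathbb T}S(\eta+a).\tag{3.10}$$

**Lemma 3.2.** *If $-\eta\sim1$ and $\rho\sim(p^\kappa+y_d-\eta)^\alpha$, then*
$$\|P-\bar P\|_{L^2(\Omega(t))}^2+\|\eta-\bar\eta\|_{L^{\alpha+2}}^{\alpha+2}\lesssim E,\qquad|\mathcal P[\phi]|\lesssim E^{1/2}\|\sqrt J\,\nabla_X\phi\|.$$

*Proof.* Convexity gives $R_{a_*}\gtrsim(\rho+\bar\rho)^{\gamma-2}(\rho-\bar\rho)^2\gtrsim|P-\bar P|^2$.

Put $s=\eta-\bar\eta$. If $s\ge-2h_p$, superadditivity of $\Psi$ on $[0,\infty)$ gives $S(h_p+s)\gtrsim|s|^{\alpha+2}$. Otherwise $y_d+a_*<0$ for $\eta<y_d<\eta+|s|/2$. On that segment $R_{a_*}\gtrsim(y_d-\eta)^{\alpha+1}$, whose integral is again $\gtrsim|s|^{\alpha+2}$. This proves the first estimate.

In Eulerian variables,
$$\mathcal P[\phi]=\int_{\Omega(t)}(P-\bar P)\operatorname{div}\phi+(\rho-\bar\rho)\phi_d-\int_{\mathbb T}\big[(\bar P-p)\,\phi\cdot\mathcal N\big]_{y_d=\eta}.$$
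We have $(\Psi-p)^2\lesssim S$ on bounded sets. Also $(\rho+\bar\rho)^{2-\gamma}\lesssim1+(y_d-\eta)^{\alpha-1}$ is integrable on vertical lines. The second estimate follows from Cauchy–Schwarz and $|\phi|^2\lesssim\int|\partial_{y_d}\phi|^2dy_d$. ∎

## 4. Estimates along the vertical fibres

Define
$$\Lambda=\int_0^z\varrho\,v^{\rm av}dz',\qquad\mathfrak h=\|Dv\|_{\mathcal W}+\|\tau-\Lambda_t\|_{\mathcal W}+\|m_t/m\|_{\mathcal W}+\|DH_b\|_\infty .$$
Through Theorem 7.1, we consider a strong solution on $[0,T]$ with data satisfying (2.2) and with $\inf\partial_zX_d>0$. We assume that
$$\int_0^T\langle t\rangle^{1+\kappa/8}\,\mathfrak h^2\,dt\le\delta^2,\qquad|F|\le\delta^{-1/2},\qquad\varepsilon\le\delta,\tag{4.1}$$
where $\delta$ is small. All constants are independent of $T$, $p$ and $\delta$. We write $\mathcal D=L[v,v]$.

**Lemma 4.1.** *The map $X$ is a bi-Lipschitz homeomorphism onto a layer with $-\eta\sim1$, $|D\eta|\lesssim\delta$ and $y_d-\eta\sim z$. Moreover,*
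$$\|D\xi\|_{\mathcal W}+|D\log m|+|D^2\log m|\lesssim\delta,\qquad m\sim P\sim\mathsf m,\qquad J\sim\partial_zX_d\sim1,$$
*and $L[\phi,\phi]\sim\|\nabla_X\phi\|^2\gtrsim\|\phi\|^2$ on $\mathbb V$.*

*Proof.* The bounds on $\xi$ and $m$ hold initially and persist because $\int_0^T\mathfrak h\lesssim\delta$. Thus $x_h\mapsto X_h(x_h,z)$ is a diffeomorphism for each $z$. In the variables $(y_h,z)$, the $z$-derivative of $X_d$ is $J/A_{dd}>0$. Hence $X$ is bi-Lipschitz onto a layer.

Testing (2.1) with $v$ gives $E'=-\mathcal D$. By (3.10), $|\Lambda|\lesssim\|\sqrt\varrho\,v\|\lesssim1$. Equation (3.8) now implies
$$\tilde\theta_t+\frac\gamma\nu m(e^\theta-1)=O(\mathfrak h),\qquad\tilde\theta:=\theta+\frac\gamma\nu\frac{\Lambda\cdot A_d}{|A_d|^2}.\tag{4.2}$$
When $|\tilde\theta|$ exceeds a fixed constant, $\theta$ and $\tilde\theta$ have the same sign. Therefore $|\theta|\lesssim1$, and so $P\sim\mathsf m$ and $J\sim1$.

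Finally, $J=A_{dd}\partial_zX_d+O(\delta^{1/2})$ by (4.1). The last assertion follows from Lemma A.1 and Poincaré's inequality. ∎

**Proposition 4.2.** *For $t\le T$,*
$$E(t)+\mathcal D(t)+\int_t^T\big(\mathcal D+\|\sqrt\varrho\,v_t\|^2\big)\lesssim\langle t\rangle^{-1-\kappa}.$$

*Proof.* **Step 1: An upper bound for $E$.** Let
$$b=\sup_{x_h}|\theta|,\qquad\omega^2=\int_0^1\mathsf m\,b^2dz,\qquad Y_0=\|DH_b\|_\infty+\int_z^1b\,dz' .$$
Then $|H|\lesssim Y_0$ and $\|DH_b\|_\infty\lesssim\min(1,\mathfrak h)$. Since $b\lesssim1$, we have $\int_0^1b\lesssim z_0+\omega z_0^{-\alpha/2}$ for all $z_0>0$. Optimizing in $z_0$ and using (A.1), we find
$$Y_0(0)^{\alpha+2}+r(0)^\alpha Y_0(0)^2+\int_0^1r^{\alpha-1}Y_0^2\lesssim\omega^2+\mathfrak h^2 .$$

Take $a=a(t)$ in (3.10). The quantity $q=h(\rho)-X_d-a=h(\rho)-h(\sigma)+H$ satisfies $|q|\lesssim rb+Y_0$. By Taylor's formula,
$$R_a=\Psi(h(\rho)-q)-\Psi(h(\rho))+\rho q\lesssim(r+|q|)^{\alpha-1}q^2\lesssim r^{\alpha-1}q^2+\mathbf 1_{\{r<Y_0\}}Y_0^{\alpha+1}.$$
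On the surface $\eta+a=h_p-H$, so $S(\eta+a)\lesssim(r(0)+Y_0(0))^\alpha Y_0(0)^2$. Consequently
$$E\lesssim\mathcal D+\omega^2+\mathfrak h^2.\tag{4.3}$$

**Step 2: Decay of $E$.** In (4.2) we have $m(e^\theta-1)/\theta\sim\mathsf m$ and $|\theta-\tilde\theta|\lesssim\mathcal D^{1/2}$. Duhamel's formula gives
$$b\lesssim\mathcal D^{1/2}+e^{-c\mathsf mt}+\int_0^te^{-c\mathsf m(t-s)}\big(\mathfrak h+\mathsf m\mathcal D^{1/2}\big)ds .$$
By Minkowski's inequality and (A.2),
$$\omega\lesssim\mathcal D^{1/2}+\langle t\rangle^{-\frac{1+\kappa}2}+\int_0^t\langle t-s\rangle^{-\frac{1+\kappa}2}\mathfrak h\,ds+\int_0^t\langle t-s\rangle^{-\frac32}\mathcal D^{1/2}ds .$$

Let $1\le t_0\le T/2$ and $t\in[t_0,2t_0]$, and split both integrals at $s=t_0/2$. The early parts are $O(t_0^{-(1+\kappa)/2})$ and $O(t_0^{-1})$, since $\int(\mathfrak h+\mathcal D)\lesssim1$. By Young's inequality, the squared $L^2(t_0,2t_0)$ norms of the late parts are $O(t_0^{1-\kappa}t_0^{-1})$ and $O(E(t_0/2))$. Thus (4.3) yields
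$$t_0E(2t_0)\le\int_{t_0}^{2t_0}E\lesssim E(t_0/2)+t_0^{-\kappa}.$$
One application gives $E\lesssim\langle t\rangle^{-1}$, and a second gives $E\lesssim\langle t\rangle^{-1-\kappa}$.

**Step 3: The acceleration.** Testing (2.1) with $v_t$ gives
$$\frac d{dt}\Big(\frac12\mathcal D-\mathcal P[v]\Big)+\|\sqrt\varrho\,v_t\|^2\le C(1+\|\nabla_Xv\|_\infty)\mathcal D .$$
By (3.7), $\|\nabla_Xv\|_\infty\lesssim1+\mathfrak h+\|\sqrt\varrho\,v_t\|$. For large $C_1$, Lemma 3.2 shows that $\mathcal Y=\frac12\mathcal D-\mathcal P[v]+C_1E\sim\mathcal D+E$, and
$$\mathcal Y'+\tfrac12\|\sqrt\varrho\,v_t\|^2+\mathcal D\le C(\mathfrak h+\mathcal D)\mathcal Y .$$
The coefficient on the right is integrable. For $t\le1$, apply Gronwall's inequality from time $0$. For $t\ge1$, apply it from a time $s\in[t/2,t]$ at which $\mathcal D(s)\le2E(t/2)/t$. ∎

Set $g=\delta^{-1}\mathfrak h+\|\sqrt\varrho\,v_t\|$, so that $\int_0^T\langle t\rangle^{1+\kappa/8}g^2\lesssim1$ and $\int_0^Tg\lesssim1$. For a small $c>0$ define
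$$k(t,z)=e^{-c\mathsf mt}+\int_0^te^{-c\mathsf m(t-s)}g\,ds,\qquad\lambda(t)=\frac1{\langle t\rangle}+g(t)+\int_0^t\frac{g(s)}{\langle t-s\rangle}ds,$$
and let $I_n=\{t\in[0,T]:2^n\le\langle t\rangle\le2^{n+1}\}$. By (A.2), and by splitting the convolutions as in Step 2,
$$k+\int_0^T\mathsf mk\,dt\lesssim1,\qquad\mathsf mk+\int_0^1r^\alpha k\,dz\lesssim\min(\lambda,\langle t\rangle^{-1/2}),\qquad\int_{I_n}\lambda^2\lesssim2^{-n}.\tag{4.4}$$
In the last bound, the logarithm from Young's inequality is absorbed by the extra weight $\langle t\rangle^{\kappa/8}$.

**Proposition 4.3.** *For $s=1,2$,*
$$|\vartheta|+\delta^{-1}|D^s\vartheta|\lesssim k,\qquad|F|+\delta^{-1}|D^sF|\lesssim1,\qquad|\nabla v|+\delta^{-1}|D^s\nabla v|\lesssim\mathsf mk+g\lesssim\lambda.$$
*Moreover, $Y=\min(1,g)+\int_z^1k\,dz'$ satisfies*
$$|H|+\delta^{-1}|DH|\lesssim Y,\qquad r^\alpha Y+r(0)^\alpha Y(0)^2+\int_0^1r^{\alpha-1}Y^2dz\lesssim\lambda.\tag{4.5}$$

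*Proof.* In (3.8) we have $|f|+\delta^{-1}|D^sf|\lesssim g$, so $|\theta|\lesssim k$. Differentiating (3.8), first with $s=1$ and then with $s=2$, gives
$$(D^s\theta)_t+\frac\gamma\nu P\,D^s\theta=O(\delta g+\delta\mathsf mk).$$
We may assume $\gamma P/\nu\ge2c\mathsf m$. Since $\int_0^te^{-2c\mathsf m(t-t')}\mathsf mk\,dt'\le k/c$, we get $|D^s\theta|\lesssim\delta k$. The bounds on $\vartheta=e^{\theta/\gamma}-1$ follow.

By (3.7), $|\nabla_Xv|+\delta^{-1}|D^s\nabla_Xv|\lesssim\mathsf mk+g$. The right side has a bounded time integral at each fixed $x$. Gronwall's inequality for $F_t=(\nabla_Xv)F$ and its horizontal derivatives gives the bounds on $F$, and then those on $\nabla v$.

Finally, (4.5) follows from (3.1), (4.4) and (A.1). ∎

## 5. Structure of the pressure force

In this section time is fixed. Let $\ell=\gamma m/\rho\sim r$, and note that
$$\ell\,\partial_z\sigma=\sigma\,\partial_zX_d,\qquad\ell\,D\sigma=(\sigma/\rho)Dm.\tag{5.1}$$
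Let $\mathbb H$ be the Hilbert space of pairs $\mathcal Q=(Q,Q_\Sigma)$ with norm
$$\|\mathcal Q\|_{\mathbb H}^2=\int\frac{\sigma J}\ell Q^2+\int_\Sigma\sigma A_{dd}Q_\Sigma^2\sim\int r^{\alpha-1}Q^2+r(0)^\alpha\int_\Sigma Q_\Sigma^2 .$$
The second component is disregarded if $p=0$. Define
$$\mathcal B\phi=(\phi_d+\ell\operatorname{div}_X\phi,\ \phi_d|_\Sigma),\qquad\mathcal J\psi=(\psi,\psi|_\Sigma).$$
The map $\mathcal B:H^1\to\mathbb H$ is bounded, and we write $\mathcal B^*\mathcal Q[\phi]=(\mathcal Q,\mathcal B\phi)_{\mathbb H}$ for $\phi\in\mathbb V$. For $\Theta\in L^2(\Omega)$ and $\mathcal H_b\in L^2(\mathbb T)$, set
$$\mathcal H=\mathcal H_b-\int_z^1\Theta\,\partial_zX_d\,dz',\qquad\mathcal L(\Theta,\mathcal H_b)=(\ell\Theta+\mathcal H,\ \mathcal H|_\Sigma).\tag{5.2}$$
We also use two functionals on $\mathbb V$:
$$\mathcal C\mathcal Q[\phi]=\int Q\operatorname{div}(\sigma w)+\int_\Sigma\sigma Q_\Sigma w_d,$$
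$$\mathcal P(\Theta,\mathcal H)[\phi]=\int\frac\pi\vartheta\Theta\operatorname{div}w+\Theta\,Dm\cdot w_h+\mathcal H\,D\cdot(\rho w_h).$$
The second is defined for any pair $(\Theta,\mathcal H)$ and has norm $\lesssim\|\mathsf m\Theta\|+\|r^\alpha\mathcal H\|$. By (3.3), $\mathcal P=\mathcal P(\vartheta,H)$. Integration by parts in $z$ gives
$$\mathcal C\mathcal J\psi[\phi]=\int\psi\,D\cdot(\sigma w_h)-\sigma w_d\,\partial_z\psi.\tag{5.3}$$

**Lemma 5.1.** *For all $\mathcal Q\in\mathbb H$,*
$$\|\mathcal C\mathcal Q-\mathcal B^*\mathcal Q\|_*\lesssim\lambda^{1/2}\|\mathcal Q\|_{\mathbb H}.\tag{5.4}$$
*If $\mathcal Q=\mathcal L(\Theta,\mathcal H_b)$, then*
$$\mathcal C\mathcal Q[\phi]=\int\sigma\ell\Theta\,\partial_zw_d+Q\,D\cdot(\sigma w_h),\qquad\|\mathcal C\mathcal Q\|_*\lesssim\|\mathsf m\Theta\|+\|\mathcal H_b\|,\tag{5.5}$$
$$\|r^{(\alpha-1)/2}\mathcal H\|\lesssim\|\mathcal Q\|_{\mathbb H}\lesssim\|\mathsf m^{1/2}\Theta\|+\|\mathcal H_b\|,\tag{5.6}$$
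$$\|\mathcal P(\Theta,\mathcal H)-\mathcal C\mathcal Q\|_*\lesssim\|k\,\mathsf m\Theta\|+\|k\,r^\alpha\mathcal H\|.\tag{5.7}$$

*Proof.* By (3.2),
$$\operatorname{div}(\sigma w)=\frac{\sigma J}\ell(\phi_d+\ell\operatorname{div}_X\phi)+\frac\sigma{\gamma m}G\cdot w_h .$$
On $\Sigma$ we have $DX_d=-DH$, so $w_d=A_{dd}\phi_d+O(Y(0)|\phi|)$. Also $|G|\lesssim r^\alpha Y+\mathsf mk$, whence $\int_0^1\mathsf m^{-1}\sup_{x_h}|G|^2dz\lesssim\lambda$. Estimate (5.4) follows from (4.5) and $\sup_z\|\phi\|_{L^2(\mathbb T)}\le\|\nabla\phi\|$.

The identity in (5.5) follows from (5.3) with $\psi=\mathcal H$, because the terms containing $\Theta w_d$ cancel by (5.1). The column $A_d$ is Lipschitz, so $\|w_d\|_{H^1}\lesssim\|\nabla\phi\|$. The upper bounds in (5.5) and (5.6) then follow from (A.1).

Next, (5.1) gives $\sigma\mathcal H=\sigma|_\Sigma Q_\Sigma+\int_0^zQ\,\partial_z\sigma$. In the variable $\sigma$, the function $\mathcal H$ is thus the Hardy average of $Q$, extended by $Q_\Sigma$ to $(0,p^{1/\gamma})$. Since $\partial_z\sigma\sim r^{\alpha-1}$, Hardy's inequality gives the lower bound in (5.6).

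Finally, rewrite (5.5) as
$$\mathcal C\mathcal Q[\phi]=\int\sigma\ell\Theta\operatorname{div}w+\frac\sigma\rho\Theta\,Dm\cdot w_h+\mathcal H\,D\cdot(\sigma w_h).$$
Since $\pi/\vartheta-\sigma\ell=O(\mathsf mk)$ and $\rho-\sigma=\sigma\vartheta$, we obtain (5.7). ∎

**Lemma 5.2.** *If $\mathcal Q=\mathcal L(\Theta,\mathcal H_b)$ and $\mathcal H_b$ has mean zero, then*
$$\|\sigma Q\|+\|\mathsf m\Theta\|_-+\|r^\alpha\mathcal H\|_-+\|\mathcal H_b\|_-\lesssim\|\mathcal C\mathcal Q\|_* .$$

*Proof.* Fix $\chi(z)\in C_c^\infty(\frac12,1)$ of integral one. Given $\psi\in L^2$, Lemma A.2 on $\Omega(t)$ provides $\phi\in H_0^1$ with $\operatorname{div}(\sigma w)=\sigma\psi-\chi\int\sigma\psi$ and $\|\nabla\phi\|\lesssim\|\psi\|$. By duality,
$$\|\sigma Q\|\lesssim\|\mathcal C\mathcal Q\|_*+\Big|\int\chi Q\Big| .$$

Let $\Pi=\sigma\ell\Theta$. Testing (5.5) with $\phi=\psi e_d/A_{dd}$, where $\psi\in H^1$ vanishes on $\Sigma_b$, gives
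$$\Big|\int\Pi\,\partial_z\psi\Big|\lesssim\|\mathcal C\mathcal Q\|_*\|\nabla\psi\|+\|\sigma Q\|\big(\|D\psi\|+\delta\|\psi\|\big).$$
The choices $\partial_z\psi=(1-\Delta_h)^{-1}\Pi$ and $\partial_z\psi=\Pi^{\rm av}$ yield
$$\|\Pi\|_-\lesssim\|\mathcal C\mathcal Q\|_*+\|\sigma Q\|,\qquad\|\Pi^{\rm av}\|\lesssim\|\mathcal C\mathcal Q\|_*+\delta\|\sigma Q\| .$$

Since $\mathcal H_b$ has mean zero, $\int\chi Q=\int\Gamma\Pi$ for a function $\Gamma$ supported in $\{z>\frac12\}$ with $|\Gamma|\lesssim1$ and $|D\Gamma|\lesssim\delta$. Hence $|\int\chi Q|\lesssim\|\Pi^{\rm av}\|+\delta\|\Pi\|_-$. For small $\delta$, these inequalities bound $\|\sigma Q\|+\|\Pi\|_-$.

Multiplication by bounded, horizontally Lipschitz functions is bounded in $\|\cdot\|_-$. The remaining estimates therefore follow from $\sigma\mathcal H=\sigma Q-\Pi$ and from (5.2) on $\{z>\frac12\}$. ∎

## 6. Tangential energy evolution

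From now on $\delta$ is small depending on $N$, so that every product $C_N\delta$ below is small. For $i<d$ write $Z=\partial_i^N$, $\zeta=ZX$ and $V=Zv$. Since $\zeta^{\rm av}=0$, we have $\|\zeta\|_{H^1}\lesssim|F|_N$.

### 6.1. Nonlinear estimates

A *coefficient* is a smooth function of $(F,m/\mathsf m,\varrho/r^\alpha)$. Examples are $A$ and $\vartheta$. Only finitely many coefficients occur, and they do not depend on $N$.

For a quantity $\Xi$ determined by $X$, let $\dot\Xi$ be its linearization in the direction $\zeta$, and put
$$\mathsf R\Xi=Z\Xi-\dot\Xi .$$
The constant $a(t)$ is annihilated by $Z$ and is ignored when linearizing $H$.

**Lemma 6.1.** *If $\Xi$ is a coefficient or $\Xi=H_b$, then $|\Xi|_N\lesssim|F|_N$ and, for $s=0,1$,*
$$\|D^s\mathsf R\Xi\|\le C_N\delta|F|_N,\qquad\|D^s\partial_t\mathsf R\Xi\|\le C_N\delta\big(|\nabla v|_N+\lambda|F|_N\big).$$

*Proof.* Suppose first that $\Xi$ does not involve $m$. Each term of $D^s\mathsf R\Xi$ contains at least two factors $DF$, which carry at most $N-1$ further derivatives in total. A time derivative either replaces one such factor by $D\nabla v$ or adds a factor $\nabla v$. The estimates follow from (A.3) and Proposition 4.3.

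Next, $(m-p)/\mathsf m$ is obtained from such a coefficient by the operator $\mathsf m^{-1}\int_0^z\varrho\,(\cdot)\,dz'$. This operator commutes with $D$ and $\partial_t$ and is bounded on $L^2$ by Hardy's inequality. The estimates thus hold for $m/\mathsf m$ and for its value at $z=1$. The chain rule and (A.3) give the general case.

Finally, $\|\dot\Xi\|\lesssim\|\nabla\zeta\|$, which gives $|\Xi|_N\lesssim|F|_N$. ∎

### 6.2. The good unknown

For each $i$ define
$$\mathcal Q=-\mathcal B\zeta+\mathcal L(\mathsf R\vartheta,\mathsf RH_b),\qquad\mathcal Q^\sharp=\mathcal L(Z\vartheta,ZH_b).$$
The first has a good evolution equation, and the second describes the force. The next lemma compares them.

**Lemma 6.2.** *We have*
$$\|\mathcal Q^\sharp-\mathcal Q\|_{\mathbb H}\lesssim\lambda^{1/2}|F|_N,\qquad\|\sigma(Q^\sharp-Q)\|+\|\mathcal C(\mathcal Q^\sharp-\mathcal Q)\|_*\lesssim\lambda|F|_N,\tag{6.1}$$
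$$\mathcal Q_t=-\mathcal BV+(\ell f_1,0)+\mathcal Jf_0,\qquad\|f_1\|+\|f_0\|_{H^1}\lesssim\lambda|F|_N+C_N\delta|\nabla v|_N.\tag{6.2}$$

*Proof.* Linearization gives $\dot\vartheta=-(1+\vartheta)(\operatorname{div}_X\zeta+\dot m/(\gamma m))$ and $\dot H=\dot m/\sigma-\zeta_d$. Since $\ell(1+\vartheta)=\gamma m/\sigma$, the terms with $\dot m$ cancel in $\ell\dot\vartheta+\dot H$. Thus
$$\ell\dot\vartheta+\dot H=-\zeta_d-\ell(1+\vartheta)\operatorname{div}_X\zeta,\qquad\dot H|_\Sigma=-\zeta_d,\qquad\partial_z\dot H=\dot\vartheta\,\partial_zX_d+\vartheta\,\partial_z\zeta_d .$$
It follows that
$$\mathcal Q^\sharp-\mathcal Q=\mathcal J\psi-\mathcal L(\vartheta\operatorname{div}_X\zeta,0),\qquad\psi=\int_z^1\vartheta\,(\partial_z\zeta_d-\partial_zX_d\operatorname{div}_X\zeta)\,dz' .$$

We have $\mathsf mk+\mathsf mk^2\lesssim\lambda$. Hence (A.1), (5.3), (5.5) and (5.6) prove (6.1), except for the term $\int\sigma w_d\,\partial_z\psi$. We split this term by (3.5).

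Since $|DX_d|\lesssim r+Y$, we have $\sigma|\vartheta||DX_d|\lesssim\lambda$. The $\Gamma_2$ part is therefore $O(\lambda\|\nabla\zeta\|\|\nabla\phi\|)$. For the $\Gamma_1$ part we use $H^{-1/2}$–$H^{1/2}$ duality on each horizontal slice:
$$\Big|\int\sigma\vartheta\,\Gamma_1(F)[D\zeta]\,w_d\Big|\lesssim\int_0^1r^\alpha k\,\|\zeta\|_{H^{1/2}(\mathbb T)}\|w_d\|_{H^{1/2}(\mathbb T)}dz\lesssim\lambda|F|_N\|\nabla\phi\| .$$
The last step uses the trace theorem and (4.4). This proves (6.1).

The identity in (6.2) holds with
$$\ell f_1=\partial_t(\ell\,\mathsf R\vartheta)-[\partial_t,\ell\operatorname{div}_X]\zeta,\qquad f_0=\partial_t\Big(\mathsf RH_b-\int_z^1\mathsf R\vartheta\,\partial_zX_d\,dz'\Big).$$
The estimate follows from Lemma 6.1 and $|\ell_t|\lesssim\lambda\ell$. ∎

Summing over $i<d$, set
$$\mathcal E_N=\sum_i\big(\|\sqrt\varrho\,V\|^2+\|\mathcal Q\|_{\mathbb H}^2\big),\qquad\mathcal S^2=\sum_i\|\mathcal B^*\mathcal Q\|_*^2,\qquad\mathcal R=\lambda|F|_N+(\lambda\mathcal E_N)^{1/2}.$$

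**Lemma 6.3.** *We have $\|\sigma Q\|\lesssim\mathcal S+\mathcal R$, and*
$$\int\varrho V_t\cdot\phi+L[V,\phi]=\mathcal B^*\mathcal Q[\phi]+\mathcal F[\phi],\qquad\|\mathcal F\|_*\lesssim\mathcal R+C_N\delta(\mathcal S+|\nabla v|_N).\tag{6.3}$$

*Proof.* By (5.4) and (6.1),
$$\|\mathcal C\mathcal Q^\sharp-\mathcal B^*\mathcal Q\|_*\lesssim\mathcal R.\tag{6.4}$$
The bound on $\sigma Q$ follows from Lemma 5.2, applied to $\mathcal Q^\sharp$, and (6.1).

Let $\Upsilon$ stand for $\mathsf m\vartheta$ or $r^\alpha H$, so that $|\Upsilon|+\delta^{-1}|D\Upsilon|\lesssim\lambda$. Put $\mathcal U=|\mathsf m\vartheta|_{N-1}+|r^\alpha H|_{N-1}$. By (3.3), $\mathcal P[\phi]$ is a sum of terms $\int\Upsilon\,\Xi\,\nabla\phi$ and $\int\Upsilon\,\Gamma\phi$, where $\Gamma=\Xi_1D\Xi_2$ and $\Xi,\Xi_1,\Xi_2$ are coefficients. Apply $Z$ to $\Upsilon\Xi$ and $\Upsilon\Gamma$. There are three kinds of terms.

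* The terms in which all derivatives fall on $\Upsilon$ add up to $\mathcal P(Z\vartheta,ZH)$.
* The terms in which none falls on $\Upsilon$ have norm $\lesssim\lambda|F|_N$. For $\int\Upsilon\,Z\Gamma\,\phi$, integrate by parts once and use $\|\partial_i^{N-1}\Gamma\|\lesssim|F|_N$. This bound follows from (A.3) and $\|\partial_i^{N-1}\partial_j\Xi_2\|\le|\Xi_2|_N$.
* The other terms have norm at most $C_N\delta(\mathcal U+\lambda|F|_N)$, by (A.4) and $|D\Xi|+|D\Gamma|\lesssim\delta$.

Let $\mathcal H$ be the function (5.2) associated with $\mathcal Q^\sharp$. Then $ZH-\mathcal H$ vanishes on $\Sigma_b$, and its $z$-derivative is $Z(\vartheta\,\partial_zX_d)-Z\vartheta\,\partial_zX_d$. By (A.1) and (A.4),
$$\|r^\alpha(ZH-\mathcal H)\|\lesssim\lambda|F|_N+C_N\delta\,\mathcal U.\tag{6.5}$$
By (5.6), (5.7) and (6.1),
$$\|\mathcal P(Z\vartheta,\mathcal H)-\mathcal C\mathcal Q^\sharp\|_*\lesssim\lambda|F|_N+\lambda^{1/2}\|\mathcal Q^\sharp\|_{\mathbb H}\lesssim\mathcal R .$$
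Together with (6.4), these estimates give $\|Z\mathcal P-\mathcal B^*\mathcal Q\|_*\lesssim\mathcal R+C_N\delta\,\mathcal U$.

Since $|\Upsilon|_{N-1}\le C_N\sum_i\|Z\Upsilon\|_-$, Lemma 5.2 and (6.4)–(6.5) yield $\mathcal U\le C_N(\mathcal S+\mathcal R+\delta\,\mathcal U)$. Hence $\mathcal U\le C_N(\mathcal S+\mathcal R)$.

Finally, the viscous commutator has norm $\lesssim\lambda|F|_N+C_N\delta|\nabla v|_N$ by (A.4). This proves (6.3). ∎

### 6.3. The growth estimate

**Proposition 6.4.** *There is $\beta>0$, independent of $N$, such that for $\delta\le\delta(N)$,*
$$|F|_N^2+|\sqrt\varrho\,v|_N^2+\int_0^t|\nabla v|_N^2\lesssim\varepsilon^2\langle t\rangle^{2\beta}.$$

*Proof.* The field $\phi_0=(1-z)f_0e_d$ belongs to $\mathbb V$, and
$$\mathcal Jf_0=\mathcal B\phi_0+(zf_0-\ell\operatorname{div}_X\phi_0,\,0).$$
Since $z\lesssim\ell$, it follows that
$$|(\mathcal Q,(\ell f_1,0)+\mathcal Jf_0)_{\mathbb H}|\lesssim(\|\sigma Q\|+\mathcal S)(\|f_1\|+\|f_0\|_{H^1}).$$

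Test (6.3) with $V$ and (6.2) with $\mathcal Q$. The terms $(\mathcal Q,\mathcal BV)_{\mathbb H}$ cancel, and the weights of $\mathbb H$ have logarithmic time derivative $O(\lambda)$. Thus
$$\mathcal E_N'+c|\nabla v|_N^2\le C\mathcal R^2+C\mathcal R\mathcal S+C_N\delta\,\mathcal S^2.\tag{6.6}$$

To recover $\mathcal S$ we test with the Riesz representative of the force, a device also used in [2]. Define $\Phi\in\mathbb V$ by $\int\nabla\Phi:\nabla\phi=\mathcal B^*\mathcal Q[\phi]$. Then
$$\|\nabla\Phi\|=\|\mathcal B^*\mathcal Q\|_*\lesssim\|\mathcal Q\|_{\mathbb H},\qquad\|\nabla\Phi_t\|\lesssim|\nabla v|_N+\mathcal R+\lambda\|\mathcal Q\|_{\mathbb H},$$
where the second bound uses (6.2). Testing (6.3) with $\Phi$ gives
$$\tfrac12\mathcal S^2-\frac d{dt}\sum_i\int\varrho V\cdot\Phi\le C\big(|\nabla v|_N^2+\mathcal R^2\big).$$
Add a small multiple of this inequality to (6.6). For small $C_N\delta$, we obtain a functional $\tilde{\mathcal E}\sim\mathcal E_N$ with
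$$\tilde{\mathcal E}'+c|\nabla v|_N^2\le C\lambda\tilde{\mathcal E}+C\lambda^2|F|_N^2 .$$

Since $F_t=\nabla v$, the function $\mathcal G=\tilde{\mathcal E}+\langle t\rangle^{-1}|F|_N^2$ satisfies
$$\mathcal G'+c|\nabla v|_N^2\le C\big(\langle t\rangle^{-1}+\langle t\rangle\lambda^2\big)\mathcal G,\qquad\mathcal G(0)\lesssim\varepsilon^2 .$$
By (4.4), $\int_0^t\langle s\rangle\lambda^2\,ds\lesssim\log(2+t)$. None of these constants depends on $N$, so Gronwall's inequality completes the proof. ∎

## 7. A priori estimates

Fix $N\ge10$ so large that $\varsigma=10/(N+1)$ satisfies $\varsigma(\beta+2)\le\kappa/8$. Then fix $\delta$ so small that all the preceding results apply and Proposition 4.3 gives $|F|\le\frac12\delta^{-1/2}$.

**Theorem 7.1.** *Under assumption (4.1),*
$$\sup_{t\le T}|F|_9+\int_0^T\langle t\rangle^{1+\kappa/8}\mathfrak h^2\,dt\le C_N\varepsilon^\varsigma .$$

*Proof.* **Step 1: Decay of horizontal derivatives.** By (4.4), $k\lesssim\min(1,\langle t\rangle^{-1/2}\mathsf m^{-1})$, so $\|k\|\lesssim\langle t\rangle^{-\kappa/4}$. Apply Lemma 5.2 and (5.7) to $\mathcal L(\vartheta,H_b)$, and bound $\mathcal P$ by means of (2.1). For $W=(\nabla v,\mathsf m\vartheta,r^\alpha H,H_b,\mathcal T)$ this gives
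$$\|W\|_-\lesssim\|\nabla v\|+\|\sqrt\varrho\,v_t\|+\lambda\langle t\rangle^{-\kappa/4}.$$
We also have $|W|_N\le C_N(|\nabla v|_N+(1+\lambda)|F|_N)$.

By Propositions 4.2 and 6.4, the $L^2(I_n)$ norms of $\|W\|_-$ and $|W|_N$ are at most $C2^{-n(1/2+\kappa/4)}$ and $C_N\varepsilon2^{n(\beta+1/2)}$, respectively. The interpolation inequality $|W|_9\le C_N\|W\|_-^{1-\varsigma}|W|_N^\varsigma$ and the choice of $N$ yield
$$\big\||W|_9\big\|_{L^2(I_n)}\le C_N\varepsilon^\varsigma2^{-n(1/2+\kappa/8)},\qquad\big\|\|W\|\big\|_{L^2(I_n)}\le C_N2^{-n(1/2+\kappa/8)}.\tag{7.1}$$
Integrating $F_t=\nabla v$, we obtain $|F|_9\le C_N\varepsilon^\varsigma$.

By Lemma 3.2 and Proposition 4.2, $\|X_d|_\Sigma-\bar\eta\|\lesssim\langle t\rangle^{-\kappa}$. Interpolating the fifth derivative between this bound and the bound on $|F|_9$ gives
$$\|DX_d|_\Sigma\|_{\mathcal W}\le C_N\varepsilon^{\varsigma/2}\langle t\rangle^{-4\kappa/9}.\tag{7.2}$$

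**Step 2: Estimate of $\mathfrak h$.** Sobolev embedding gives $\|Dv\|_{\mathcal W}+\|DH_b\|_\infty\lesssim|W|_9$. By (3.1), (3.4) and (A.5),
$$\|\tau-\tau^{\rm av}\|_{\mathcal W}^2\lesssim|W|_9\big(\|\sqrt\varrho\,v_t\|+\|W\|+|W|_9\big),$$
$$|\tau^{\rm av}-\Lambda_t|\lesssim\|G\|_{L^1}\lesssim|W|_9+|F|_9\|W\| .$$

For $m_t$ we use (3.5), (3.6) and the two bounds
$$\mathsf m^{-1}\int_0^z\varrho|\psi|\,dz'\lesssim\frac1z\int_0^z|\psi|\,dz',\qquad\|DX_d(\cdot,z)\|_{W^{2,\infty}(\mathbb T)}\lesssim\|DX_d|_\Sigma\|_{\mathcal W}+z^{1/2}|F|_9 .$$
By Cauchy–Schwarz in $z'$, they give
$$\|m_t/m\|_{\mathcal W}\lesssim\|Dv\|_{\mathcal W}+\lambda\|DX_d|_\Sigma\|_{\mathcal W}+|F|_9\big(\|W\|+|W|_9\big).$$

Combining these estimates with (7.1), (7.2), (4.4) and Proposition 4.2, we find
$$\|\mathfrak h\|_{L^2(I_n)}^2\le C_N\varepsilon^\varsigma2^{-n(1+\kappa/4)}.$$
Multiply by $2^{n(1+\kappa/8)}$ and sum over $n$. ∎

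*Proof of Theorem 2.1.* Choose $\varepsilon_0\le\delta$ so that $C_N\varepsilon_0^\varsigma\le\delta^2/2$. The form $L$ is coercive at $t=0$ by Lemma A.1, so Proposition 3.1 gives a local solution. For a short time it satisfies (4.1) and $\inf\partial_zX_d>0$.

These conditions are strictly improved by Lemma 4.1, Proposition 4.3 and Theorem 7.1. By continuity they hold on the whole interval of existence. Propositions 4.2, 4.3 and 6.4 then bound all the quantities in Proposition 3.1 on finite time intervals, so the solution is global.

Estimate (2.4) follows from Lemma 4.1, Proposition 4.3 and (4.4). Estimate (2.5) follows from Proposition 4.2 and Lemma 3.2, since $1+\kappa=2-1/\gamma$. Finally, (2.6) follows from Theorem 7.1 and Proposition 6.4. ∎

*Proof of Theorem 2.2.* (1) By uniqueness the flow is planar and vertical. Thus $m=\kappa z^{\alpha+1}$, $\mathfrak h=0$, and initially $\theta=\theta_0:=\log(\alpha+1)>0$. Since $|\Lambda|\lesssim\mathsf m^{1/2}$, equation (4.2) gives $|\theta-\theta_0|\lesssim\mathsf mt+\mathsf m^{1/2}$. Hence $\theta\ge\theta_0/2$ wherever $\mathsf m\langle t\rangle\le c$.

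For planar flows, $U=\int_0^1\varrho\big(\frac{\rho^{\gamma-1}}{\gamma-1}+\frac m\rho\big)dz$. The integrand has a nondegenerate minimum at $P=m$. Therefore
$$E\gtrsim\int_0^1\mathsf m\theta^2dz\gtrsim\langle t\rangle^{-1-\kappa}.$$
Also $\theta_t=-\gamma\operatorname{div}u$, and $|\theta|\lesssim k\to0$ as $t\to\infty$ for each $z>0$. Thus $\int_t^\infty\|\operatorname{div}u\|_\infty\ge\theta_0/(2\gamma)$ for every $t$, and the integral diverges.

(2) The limiting data satisfy (2.2)–(2.3) with $p=0$. Estimate (3.9) holds for $v-v^n$ with the additional term
$$C\big(p_n^2+\|\varrho_n-\varrho\|^2+\|\varrho_n-\varrho\|_{L^1}\|\sqrt{\varrho_n}\,v_t^n\|^2\big)$$
on the right, because $|\varrho_n-\varrho|\lesssim\varrho_n$. Gronwall's inequality gives convergence on bounded time intervals. By Proposition 4.2, $\int_t^\infty(\|\nabla v^n\|+\|\nabla v\|)\lesssim\langle t\rangle^{-\kappa/2}$ uniformly in $n$. Hence the convergence is uniform on $[0,\infty)$. ∎

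## Appendix A. Analytic tools

### A.1. Weighted inequalities

Let $s>0$ and $B=\int_z^1b\,dz'$. The identity $r(0)^sB(0)^2+s\int_0^1r^{s-1}B^2=2\int_0^1r^sBb$ gives
$$r(0)^sB(0)^2+\int_0^1r^{s-1}B^2\le C_s\int_0^1r^{s+1}b^2.\tag{A.1}$$
We use this with $s=\alpha$ and $s=2\alpha+1$. By scaling, uniformly in $p\in[0,M]$,
$$\mathsf me^{-c\mathsf mt}\lesssim\langle t\rangle^{-1},\qquad\int_0^1\mathsf m^se^{-c\mathsf mt}dz\le C_s\langle t\rangle^{-s-\kappa}\quad(s\ge0).\tag{A.2}$$

### A.2. Product and embedding estimates

The Gagliardo–Nirenberg–Moser inequality states that, for $s_1+\dots+s_l\le s$,
$$\Big\|\prod_iD^{s_i}f_i\Big\|_{L^2(\mathbb T)}\le C_{s,l}\sum_i\|f_i\|_{H^s(\mathbb T)}\prod_{i'\ne i}\|f_{i'}\|_\infty.\tag{A.3}$$
Applying it on each slice to $Df_1$ and $Df_2$ gives
$$\|Z(f_1f_2)-f_1Zf_2-f_2Zf_1\|\le C_N\big(\|Df_1\|_\infty|f_2|_{N-1}+\|Df_2\|_\infty|f_1|_{N-1}\big).\tag{A.4}$$
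If $f|_\Sigma=0$, each horizontal Fourier mode satisfies $\sup_z|\hat f|^2\le2\|\hat f\|_{L^2_z}\|\partial_z\hat f\|_{L^2_z}$. Since $H^4(\mathbb T)\subset W^{2,\infty}(\mathbb T)$,
$$\|f\|_{\mathcal W}^2\lesssim\|f\|_{L^2(0,1;H^8(\mathbb T))}\|\partial_zf\|.\tag{A.5}$$

### A.3. Korn's inequality and the divergence equation

Let $O=\{\eta<y_d<0\}$, where $-\eta\sim1$ and $\|D\eta\|_\infty$ is small.

**Lemma A.1.** *If $u\in H^1(O)$ vanishes on $\{y_d=0\}$, then $\int_O\mathbb Su:\nabla u\sim\int_O|\nabla u|^2$.*

*Proof.* For constant $\eta$ this is Korn's inequality. When $d=3$ and $\mu'=0$, it follows by compactness from the trace-free version [3], since a conformal Killing field vanishing on a plane is zero. The inequality survives changes of variables whose gradient is close to the identity. Vertical rescaling therefore gives the general case with a uniform constant. ∎

**Lemma A.2.** *Let $\mathsf d=y_d-\eta$, and suppose that $\sigma\sim(p^\kappa+\mathsf d)^\alpha$ and $|\nabla\sigma|\lesssim\sigma/\mathsf d$. If $f/\sigma\in L^2(O)$ and $\int_Of=0$, then there is $\phi\in H_0^1(O)$ with $\operatorname{div}(\sigma\phi)=f$ and $\|\nabla\phi\|_{L^2}\lesssim\|f/\sigma\|_{L^2}$.*

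*Proof.* We follow the decomposition method of [5]. Let $\bar f=\int f\,dy_d$, and take a bump function $\chi(y_d)$ of integral one supported in $(\frac12\max\eta,0)$. The field
$$\mathbf g=\Big(\chi\,D\Delta_h^{-1}\bar f,\ \int_\eta^{y_d}(f-\chi\bar f)\Big)$$
satisfies $\operatorname{div}\mathbf g=f$, and $\mathbf g_d=0$ on the bottom. Since $\sigma$ is comparable to an increasing function of $\mathsf d$, Hardy's inequality gives $\|\mathbf g/(\sigma\mathsf d)\|_{L^2}\lesssim\|f/\sigma\|_{L^2}$.

Cover $O$ by boxes $B_l\subset O$ of bounded overlap, with side lengths comparable to their distance from the top; they may touch the bottom. Take a subordinate partition of unity $\chi_l$ with $|\nabla\chi_l|\lesssim1/\mathsf d$. Then $f_l=\operatorname{div}(\chi_l\mathbf g)$ has integral zero, and $\sum_l\|f_l/\sigma\|_{L^2}^2\lesssim\|f/\sigma\|_{L^2}^2$.

Bogovskiĭ's theorem [6, Lemma III.3.1] gives $\psi_l\in H_0^1(B_l)$ with $\operatorname{div}\psi_l=f_l$ and $\|\nabla\psi_l\|_{L^2}\lesssim\|f_l\|_{L^2}$. On each box $\sigma$ is comparable to a constant. By Poincaré's inequality on the boxes, $\phi=\sigma^{-1}\sum_l\psi_l$ has the required properties. ∎
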